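# Optimal confidence bands for every monotone and every convex function, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For multivariate monotone or convex regression, we show that one explicit honest confidence band has, at every function in the class, the smallest possible expected volume up to a factor depending only on the dimension. No smoothness is assumed, and the result holds for every sample size. We also settle the corresponding question for confidence intervals at a point. For convex functions, constant-factor optimality at every function is possible in every dimension. For monotone functions it is impossible when $d\ge2$, and the price is $(\log n)^{(d-1)/2+o(1)}$. Finally, we obtain a convex regression estimator that attains the minimax rate in every dimension, with no logarithmic factor, in nearly linear time per evaluation.

## 1. Introduction

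Let $\Omega\subset\mathbb R^d$ be open and convex, with volume $|\Omega|=1$. We observe
$$dY=f\,dx+\varepsilon\,dW,\qquad \varepsilon=n^{-1/2},$$
where $W$ is Gaussian white noise. The function $f$ belongs to one of two classes $\mathcal F$:

- $\mathcal C$, the real-valued convex functions in $L^2(\Omega)$;
- $\mathcal M$, the real-valued, coordinatewise nondecreasing Borel functions in $L^2(\Omega)$, with $\Omega=(-\frac12,\frac12)^d$.

Fix $\alpha\in(0,1/4]$. A jointly measurable band $(L,U)$ is *honest* if $P_g(L\le g\le U\text{ on }\Omega)\ge1-\alpha$ for all $g\in\mathcal F$. Its width is $\Delta=(U-L)_+$. Honest intervals $I$ for the value at a point $x$ are defined in the same way, and we put
$$\mathrm{Len}^*(f,x)=\inf\{\mathbb E_f|I|: I\text{ honest}\}.$$
The intervals in this infimum may be designed with knowledge of $f$. The question is whether a single procedure can match such a benchmark at all $f$ at once.

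Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $d$.

### 1.1 Previous results

**Bands.** Dümbgen [7] constructed honest multiscale bands for $d=1$, and Datta, Mukherjee and Sen [5] extended them to all $d$. The bands in [5] adapt to Hölder smoothness and to the number of active coordinates. Their lower bounds concern the maximal width near a point where $f$ is $C^1$ with positive partial derivatives, or $C^2$ with nonsingular Hessian. For convex $f$, their upper and lower bounds match only when the Hessian is diagonal.

**Intervals.** For $d=1$, Cai, Low and Xia [4] attained $\mathrm{Len}^*$ within a constant factor at every monotone and every convex function. Cai and Low [2] developed the analogous theory for estimating convex functions. For monotone functions with $d\ge2$, Kwon and Kwon [13] obtain adaptation over Hölder classes, and Deng, Han and Zhang [6] obtain asymptotically valid intervals under local smoothness.

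**Estimation.** The minimax squared risk of bounded convex regression on a polytope is of order $n^{-4/(d+4)}$ [9]. The same rate holds for Lipschitz convex regression on any convex body, and least squares is polynomially suboptimal for both problems when $d\ge5$ [11]. For $d\ge 5$, the best efficient estimator we know of is that of Kur and Putterman [12]. Its risk bound has an extra factor of up to $(\log n)^{3d}$, which they conjecture to be unnecessary, and it runs in time $n^{O(d)}$.

### 1.2 New results

For convex $f$ and $x\in\Omega$, put
$$D_x=(\Omega-x)\cap(x-\Omega),\qquad g_x(h)=\tfrac12\big(f(x+h)+f(x-h)\big)-f(x),$$
$$M_x(t)=\{h\in D_x:g_x(h)\le t\},\qquad V(x,t)=|M_x(t)|.$$
For monotone $f$, write $\Pi(h)=h_1\cdots h_d$ and put $V=\min(V^+,V^-)$, where
$$V^\pm(x,t)=\sup\{\Pi(h):h\ge0,\ x\pm h\in\Omega,\ |f(x\pm h)-f(x)|\le t\}.$$
In both cases define, with $\lambda(0)=\infty$,
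$$\lambda(v)=\varepsilon\sqrt{v^{-1}\log\frac1{\alpha v}},\qquad w_f(x)=\inf\{t>0:t\ge\lambda(V(x,t))\}.$$

**Theorem 1 (bands).** *Let $\mathcal F$ be $\mathcal C$ or $\mathcal M$.*

*(a) The band of Section 4.1 is honest. Its width $\hat\Delta$ satisfies $\mathbb E_f\hat\Delta(x)^2\le Cw_f(x)^2$ for all $f\in\mathcal F$ and $x\in\Omega$.*

*(b) For every honest band, every $f\in\mathcal F$ and $1\le p<2$,*
$$\mathbb E_f\int_\Omega\Delta^p\ \ge\ c_{d,p}\int_\Omega w_f^p .$$

Taking $p=1$ gives, for every $f\in\mathcal F$,
$$\mathbb E_f\int\hat\Delta\ \le\ C\inf_{\text{honest bands}}\mathbb E_f\int\Delta .$$
To our knowledge this is new even for $d=1$. The restriction $p<2$ loses nothing, since every honest band has $\mathbb E_f\int\Delta^2=\infty$ (Section 4.3).

For example, let $f(x)=\langle x,Hx\rangle$ be convex, with $H$ of rank $r\ge1$. At a fixed point, $w_f$ has order $(\log n/n)^{2/(r+4)}$, whatever the orientation of $H$. For $(x_1+\dots+x_d)^2$ the exponent is $2/5$, while [5] guarantees $2/(d+4)$.

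Next, for convex $f$ and $\tau>0$, let $\rho_f(x,\tau)$ be the unique solution $\rho>0$ of
$$\rho^2\,|M_x(\rho)|=\tau^2 .$$

**Theorem 2 (convex functions at a point).** *Let $\mathcal F=\mathcal C$ and $x\in\Omega$.*

*(a) There is an explicit honest interval $\hat I$ such that, for all $f\in\mathcal C$,*
$$c\,\mathbb E_f|\hat I|\ \le\ \rho_f\big(x,\varepsilon\sqrt{\log(1/\alpha)}\big)\ \le\ C\,\mathrm{Len}^*(f,x).$$

*(b) There is an explicit estimator with $\mathbb E_f(\hat f(x)-f(x))^2\le C\rho_f(x,\varepsilon)^2$ for all $f\in\mathcal C$. For each $f$ there is $g\in\mathcal C$ such that every estimator has risk at least $c\rho_f(x,\varepsilon)^2$ at $f$ or at $g$.*

**Theorem 3 (monotone functions at a point).** *Let $\mathcal F=\mathcal M$ and $d\ge2$, and define*
$$\mathrm{Price}_n=\inf_{I\ \mathrm{honest}}\ \sup_{f\in\mathcal M,\ |f|\le1}\frac{\mathbb E_f|I|}{\mathrm{Len}^*(f,0)} .$$
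*For large $n$, with constants depending on $d$ and $\alpha$,*
$$c\,(\log\log n)^{-(d+3)/2}\le\frac{\mathrm{Price}_n}{(\log n)^{(d-1)/2}}\le C(\log\log n)^{1/2}.$$

Thus the convex half of the Cai–Low–Xia theorem holds in all dimensions, and its monotone half holds only in dimension one.

The last theorem concerns i.i.d. pairs $(X_i,Y_i)$, $i\le n$. Assume that $X_i$ has a known density $q\ge q_0>0$ on $\Omega$, that $f(x)=\mathbb E(Y_i\mid X_i=x)$ is convex, and that $\mathbb E(Y_i^2\mid X_i)\le1$. After rescaling, the last condition says that $f$ and the noise variance have known bounds. In this model put $\varepsilon=(nq_0)^{-1/2}$.

**Theorem 4 (regression).** *There is an explicit estimator with the following properties.*

*(a) For all $x$, $\ \mathbb E(\hat f(x)-f(x))^2\le C\min\{1,\rho_f(x,\varepsilon)^2\}$.*

*(b) If $\Omega$ is triangulated into $k$ simplices, then $\mathbb E\|\hat f-f\|_2^2\le C(k\varepsilon^2)^{4/(d+4)}$. If $f$ is affine on each simplex, then also $\mathbb E\|\hat f-f\|_2^2\le Ck\varepsilon^2\log^d(en)$.*

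*(c) Let $\Omega$ be arbitrary, translated to contain $0$, and let $f$ be Lipschitz. With $\delta=\frac12n^{-2/(d+4)}$, the estimator $\hat f((1-\delta)\,\cdot)$ has squared $L^2$ risk $O(n^{-4/(d+4)})$. The constant depends only on $\Omega$, $q_0$ and the Lipschitz constant.*

*(d) If $n\ge3$ and $\operatorname{dist}(x,\partial\Omega)\ge1/n$, an algorithm returns $\hat f(x)$ with probability at least $1-1/n$. It uses $Cn(\log n)^C$ real arithmetic operations and $C(\log n)^C$ tests of whether an ellipsoid lies in $\Omega$.*

Using the algorithm's output, and $0$ within $1/n$ of the boundary, adds only $O(1/n)$ to the integrated risk. The estimator need not itself be convex. None of our constants has been optimized.

### 1.3 Sources of ideas

The multiscale penalty comes from [7, 8], and the two-scale bias bound from [4]. The sets $M_x(t)$ are functional versions of Macbeath regions, and Lemma 2 is modelled on the comparison of such regions with caps [1]. Mixture lower bounds for bands appear in [3, 7], and moment matching in [10, 14]. Lemma 9 uses Minty's change of variables [15].

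## 2. Convex geometry

A *body* is a bounded, origin-symmetric convex set with nonempty interior. Write $\|\cdot\|_K$ for its gauge, $K^\circ$ for its polar, and $\mathbb B$ for the open unit ball.

By John's theorem, every body has a linear image between $\mathbb B$ and $\sqrt d\,\overline{\mathbb B}$. Hence $|K||K^\circ|\ge c$. Also, for bodies $K'\subset K$,
$$K\subset C\,\frac{|K|}{|K'|}\,K'.\tag{1}$$
To see this, normalize $K'$ by John's theorem. For $y\in K$, the cone with apex $y$ over $\mathbb B\cap y^\perp$ lies in $K$ and has volume $c|y|$.

Let $\mathcal N$ consist of the ellipsoids $A\mathbb B$ with $A$ lower triangular, $A_{ii}\in\{2^k:k\in\mathbb Z\}$, and $A_{ij}\in\frac{A_{ii}}{2d}\mathbb Z$. This family is countable and closed under halving.

**Lemma 1.** *(a) Every body $K$ contains some $E\in\mathcal N$ with $K\subset9\sqrt d\,E$.*

*(b) For an open centred ellipsoid $E_0$ and $\mu\ge2$, at most $\mu^C$ members $E$ of $\mathcal N$ satisfy $E_0/\mu\subset E\subset\mu E_0$.*

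*Proof.* Write $E_0=A_0\mathbb B$ with $A_0$ lower triangular and positive on the diagonal. Parametrize $\mathcal N$ by $A=A_0T$, with $T$ lower triangular. Given the rows of $T$ above row $i$, the entry $T_{ii}$ ranges over a geometric progression of ratio 2. Each $T_{ij}$, $j<i$, then ranges over an arithmetic progression of step $T_{ii}/(2d)$.

In (b) we have $|T_{ij}|\le\mu$ and $T_{ii}\ge1/\mu$. So each entry has at most $C\mu^2$ possible values.

For (a), let $E_0$ be the John ellipsoid of $K$. Choose $T_{ii}\in(\frac14,\frac12]$ and $|T_{ij}|\le1/(8d)$ for $j<i$. The singular values of $T$ lie in $[\frac18,\frac58]$, so $E_0/8\subset E\subset E_0$. ∎

Let $f\in\mathcal C$. The function $g_x$ is even, convex and nonnegative, with $g_x(0)=0$. So $M_x(t)$ is a body, and
$$M_x(t)\subset M_x(\mu t)\subset\mu M_x(t)\qquad(\mu\ge1).\tag{2}$$
In particular $|M_x(t)|$ is continuous in $t$, and $\rho_f$ is well defined.

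Put $\mathcal N_x=\{E\in\mathcal N:E\subset D_x\}$ and $b(E)=|E|^{-1}\int_Eg_x$. The mean of $f$ over $x+E$ is $f(x)+b(E)$, and
$$0\le b(E/2)\le b(E)/2,\qquad \sup_{E/2}g_x\le2^db(E).\tag{3}$$
The last bound is Jensen's inequality on $h+E/2\subset E$, for $h\in E/2$.

**Lemma 2.** *For $x\in\Omega$ and $t>0$ there is an affine function $\ell$, depending measurably on $x$, such that $\psi=\ell-f$ satisfies*
$$\psi(x)=t,\qquad\psi\le(d+2)t,\qquad\{\psi>0\}\subset x+(d+1)M_x(t).$$

*Proof.* Among affine $\ell$ with $\ell(x)=f(x)+t$, minimize $\int(\ell-f)_+^2$. As a function of the slope this is differentiable and coercive. It is strictly convex because $\ell>f$ near $x$. The minimizer is therefore unique, and it is measurable in $x$ by joint continuity. It satisfies $\int(y-x)\psi_+(y)\,dy=0$.

Thus the bounded open convex set $\{(y,s):y\in\Omega,\ |s|<\psi(y)\}$ has centroid $(x,0)$. By Minkowski's classical inclusion, such a set $K\subset\mathbb R^{d+1}$ with centroid $0$ satisfies $-K\subset(d+1)K$.

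Suppose $\psi(x+h)>0$, and put $h'=h/(d+1)$. The inclusion gives $x-h'\in\Omega$ and $\psi(x-h')>0$. Concavity gives $\psi(x+h')>0$. Hence
$$g_x(h')=t-\tfrac12\big(\psi(x+h')+\psi(x-h')\big)<t,$$
so $h'\in M_x(t)$. Finally, $x=\frac1{d+2}(x+h)+\frac{d+1}{d+2}(x-h')$, so concavity gives $t\ge\psi(x+h)/(d+2)$. ∎

Note that $f+\psi_+=\max(f,\ell)$ belongs to $\mathcal C$.

## 3. Lower bounds for honest procedures

The Gaussian likelihood ratio and Cauchy–Schwarz give, for any event $A$,
$$P_f(A)\le P_g(A)^{1/2}\exp\big(\|f-g\|_2^2/(2\varepsilon^2)\big).\tag{4}$$

**Lemma 3.** *Suppose $f,f+\phi\in\mathcal F$, $\phi(x)=t>0$ and $\|\phi\|_2^2\le\frac14\varepsilon^2\log(1/\alpha)$. Then every honest interval at $x$ has $P_f(|I|\ge t)\ge1/7$.*

*Proof.* By (4), $P_f(f(x)+t\notin I)\le\alpha^{3/8}$. So $I$ contains both $f(x)$ and $f(x)+t$ with probability at least $1-\alpha-\alpha^{3/8}\ge1/7$. ∎

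For bands we must show that simultaneous coverage forces extra width at a constant fraction of points. Let $S\subset\Omega$ have positive measure, and let $\pi$ be the uniform law on $S$.

A *$(t,H,a,\gamma)$-family on $S$* is a jointly measurable collection of functions $\phi_x$ and sets $A_x$ such that, for all $x\in S$,
$$f+\phi_x\in\mathcal F,\quad\phi_x(x)=t,\quad0\le\phi_x\le H1_{A_x},\quad|A_x|\le a,\quad\int|A_x\cap A_y|\,\pi(dy)\le\gamma a .$$

**Lemma 4.** *Suppose such a family exists, and put $\theta=H^2a/\varepsilon^2$. If $\theta\le\frac14\log(1/\alpha)$, or if $\gamma e^{3\theta}\le10^{-7}$, then every honest band satisfies*
$$\mathbb E_f\,|\{x:\Delta(x)\ge t\}|\ge|S|/8 .$$

*Proof.* The first case follows from Lemma 3 and Fubini's theorem.

In the second case let $k=\lceil256e^\theta\rceil$, and draw $x_1,\dots,x_{k+1}$ independently from $\pi$. Let $\mathbb Q$ be the joint law of these points and data generated from $f+\max_{i\le k}\phi_{x_i}$. Define $\mathbb Q'$ in the same way, using the maximum over $i\le k+1$. These functions lie in $\mathcal F$, since both classes are closed under maxima.

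*Step 1: the perturbation cannot be detected.* Let $\Phi=\max_{i\le k}\phi_{x_i}$ and $u(y)=\langle\Phi,\phi_y\rangle/\varepsilon^2$. Then $0\le u\le\theta$ and $\int u\,d\pi\le k\gamma\theta$. By convexity of the exponential, $\int e^u\,d\pi\le1+k\gamma e^\theta$.

Let $\Phi'$ be an independent copy of $\Phi$, and bound the maximum in $\Phi'$ by a sum. The $\chi^2$ divergence from $P_f$ of the law of the data under $\mathbb Q$ satisfies
$$1+\chi^2=\mathbb E\,e^{\langle\Phi,\Phi'\rangle/\varepsilon^2}\le(1+k\gamma e^\theta)^k\le\exp(257^2\cdot10^{-7}).$$
So the total variation distance is less than $1/8$.

*Step 2: the band must be wide at many unperturbed points.* Let $G=\{x\in S:U(x)<f(x)+t\}$. Let $F$ be the event that $x_{k+1}\in G$ and $x_1,\dots,x_k\notin G$.

By exchangeability, $\mathbb Q'(F)\le1/(k+1)$. Given the points, the signals under $\mathbb Q$ and $\mathbb Q'$ differ pointwise by at most $\phi_{x_{k+1}}$. So (4) and Jensen's inequality give
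$$\mathbb Q(F)\le\big(e^\theta/(k+1)\big)^{1/2}\le1/16 .$$
Under $\mathbb Q$, honesty gives $x_1,\dots,x_k\notin G$ with probability at least $1-\alpha$. Also, $x_{k+1}$ is independent of these points and of the data. Therefore
$$\mathbb Q(F)\ge\tfrac12\big(\mathbb Q(\pi(G)\ge\tfrac12)-\alpha\big).$$
It follows that $\mathbb Q(\pi(G)\ge\frac12)\le\frac38$. By Step 1, $P_f(\pi(G)\ge\frac12)\le\frac12$.

Hence, with $P_f$-probability at least $1/4$, both $\pi(G)<\frac12$ and $L\le f$. On this event $\Delta\ge t$ on at least half of $S$. ∎

## 4. Proof of Theorem 1

### 4.1 The band

Write $\bar Y(G)=|G|^{-1}\int_GdY$. The ellipsoids and axis-parallel boxes in $\Omega$ form a VC class. Their indicators therefore have $L^2$ covering numbers at most $(C/\eta)^C$ at radius $\eta\le1$. Dudley's entropy bound gives a continuous version of $W$ on this class, with
$$\mathbb E\sup_{|G|\le v}|W(G)|\le C\sqrt{v\log(e/v)} .$$
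By Borell's inequality, the supremum exceeds its mean by $\sqrt{2vu}$ with probability at most $e^{-u}$. See [16] for these standard facts.

Take $v=2^{-j}$ and $u=\log(2^{j+1}/\alpha)$, and sum over $j\ge0$. We obtain $\kappa=\kappa(d)$ such that, with probability at least $1-\alpha$,
$$|\bar Y(G)-\mathbb E\bar Y(G)|\le\kappa\lambda(|G|)\quad\text{for all these }G.\tag{5}$$

For $\mathcal M$, define
$$\hat U(x)=\inf_h\{\bar Y([x,x+h])+\kappa\lambda(\Pi(h))\},\qquad\hat L(x)=\sup_h\{\bar Y([x-h,x])-\kappa\lambda(\Pi(h))\}.$$
Here $h$ ranges over positive rational vectors for which the box lies in $\Omega$. For $\mathcal C$, define
$$\hat U(x)=\inf_{E\in\mathcal N_x}\{\bar Y(x+E)+\kappa\lambda(|E|)\},$$
$$\hat L(x)=\sup_{E\in\mathcal N_x}\{2\bar Y(x+E/2)-\bar Y(x+E)-3\kappa\lambda(|E/2|)\}.$$
On the event (5) the band covers $f$, by monotonicity or by (3). So it is honest.

Let $t=2w_f(x)$, so that $\lambda(V(x,t))\le t$. There are admissible windows of volume at least $cV(x,t)$ and bias at most $t$. For $\mathcal M$ this is the definition of $V$. For $\mathcal C$, apply Lemma 1(a) to $M_x(t)$. The penalties and standard deviations of these windows are at most $Ct$. This proves (a).

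### 4.2 Constructing alternatives

For a box $[0,r]$ of volume $P$ and $0\le s<1$, integrating $(u/\Pi(h))^s$ gives
$$|\{h\in[0,r]:\Pi(h)\le u\}|\le(1-s)^{-d}u^sP^{1-s}.\tag{6}$$

**Lemma 5.** *Let $\mathcal H\subset[0,\infty)^d$ be measurable, with $\Pi(h+h')\le v$ for all $h,h'\in\mathcal H$. Then $|\mathcal H|\le2d^dv$.*

*Proof.* Let $u=\sup_{\mathcal H}\Pi$. We may assume $u>0$. Choose $h^*\in\mathcal H$ with $\Pi(h^*)\ge u/2$. For $h\in\mathcal H$ we have $h_i\Pi(h^*)/h_i^*\le\Pi(h+h^*)\le v$. So $\mathcal H$ lies in a box $[0,r]$ of volume at most $(2v/u)^du$. Apply (6) with $s=1-1/d$. ∎

For $j\ge0$ put
$$v_j=2^{-j},\qquad t_j=\lambda(v_j),\qquad T_j=\{x:V(x,t_j)\le v_j\},\qquad N_j=|T_j|/v_j .$$
Then $\sqrt2\le t_{j+1}/t_j\le\sqrt3$ and $\Omega=T_0\supset T_1\supset\cdots$. Call $j\ge2$ *regular* if $0<|T_{j-2}|\le18|T_j|$.

**Lemma 6.** *There is $C_1=C_1(d)$ with the following property. Let $j$ be regular. In the monotone case, possibly replace $f$ by $-f(-\,\cdot)$. Then there is a set $S$ with $|S|\ge|T_j|/4$ that carries, for each $0<t\le t_j/2$, a $(t,H,a,\gamma)$-family with*
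$$H=C_1t,\qquad a=C_1v_j,\qquad\gamma=C_1j^dN_j^{-1/(d+1)} .$$

The reflection preserves $\mathcal M$ and maps honest bands to honest bands, so it is harmless in lower bounds.

*Proof.* The overlap condition always holds with $\gamma=1$. When checking it we may therefore assume $N_j\ge1$.

*Convex case.* Take $S=T_j$ and $\phi_x=\psi_+$ from Lemma 2. Let $K_x=(d+1)M_x(t)$ and $A_x=x+K_x$, so that $|A_x|\le Cv_j$.

Suppose that $G=A_x\cap A_y$ has volume at least $\eta v_j$, where $0<\eta\le1$. The body $K_x\cap K_y$ contains $(G-G)/2$, so its volume is at least $c\eta v_j$. By (1), $K_y\subset(C/\eta)K_x$. Hence $y-x\in K_x+K_y\subset(C/\eta)K_x$.

For fixed $x$, such points $y$ have measure at most $C\eta^{-d}v_j$. Thus
$$\int|A_x\cap A_y|\,\pi(dy)\le v_j\big(\eta+C\eta^{-d}/N_j\big).$$
Take $\eta=N_j^{-1/(d+1)}$.

*Monotone case.* After reflecting if necessary, $T^+=\{x:V^+(x,t_j)\le v_j\}$ has measure at least $|T_j|/2$. Put
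$$A_x=\{y\in\Omega:y\ge x,\ f(y)\le f(x)+t_j/2\},\qquad\phi_x(y)=(f(x)+t-f(y))_+1_{\{y\ge x\}} .$$
Then $f+\phi_x\in\mathcal M$, $\phi_x(x)=t$ and $0\le\phi_x\le t1_{A_x}$. An individual $A_x$ may be much larger than $v_j$. We show that this does not happen on average.

Parametrize pairs $x\in T^+$, $y\in A_x$ by their midpoint $m$, and set
$$\mathcal H_m=\{h\ge0:m-h\in T^+,\ m+h\in A_{m-h}\}.$$
Let $h\in\mathcal H_m$. Monotonicity gives $f(m)\le f(m-h)+t_j/2$ and $m+h\in A_m$. So every $y\in A_m$ has $f(y)\le f(m-h)+t_j$. Since $m-h\in T^+$, it follows that
$$\Pi(y-m+h)\le v_j\qquad\text{for all }y\in A_m .$$

This has two consequences. First, $V^+(m,t_j/2)\le v_j$. As $t_{j-2}\le t_j/2$, we get $m\in T_{j-2}$ whenever $\mathcal H_m$ is nonempty. Second, taking $y=m+h'$ gives $\Pi(h+h')\le v_j$ for all $h,h'\in\mathcal H_m$. By Lemma 5 and regularity,
$$\int_{T^+}|A_x|\,dx=2^d\int|\mathcal H_m|\,dm\le Cv_j|T_{j-2}|\le Cv_j|T^+| .$$
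By Markov's inequality, $|A_x|\le Cv_j$ on a set $S\subset T^+$ with $|S|\ge|T^+|/2$.

Finally, fix a point $y'$. If $y\in S$ and $y'\in A_y$, then $y'-y\in[0,1]^d$ and $\Pi(y'-y)\le v_j$. By (6) with $s=1-1/j$, these $y$ have measure at most $2j^dv_j$. Integrating over $y'\in A_x$ gives
$$\int|A_x\cap A_y|\,\pi(dy)\le Cj^dv_j/N_j.\qquad∎$$

### 4.3 Summing over scales

If $x\in T_j\setminus T_{j+1}$, then $w_f(x)\le t_{j+1}$. Hence $\int w_f^p\le3\sum_jt_j^p|T_j|$.

If $j\ge2$ is not regular, then $t_j^p|T_j|\le\frac12t_{j-2}^p|T_{j-2}|$. Absorbing these terms in finite partial sums and passing to the limit gives
$$\int w_f^p\le Ct_0^p+C\sum_{j\text{ regular}}t_j^p|T_j| .\tag{7}$$

From now on constants may depend on $p$. Let $\delta=(2-p)/4$. Choose $J\ge1$ so that $C_1j^d2^{-\delta j/(2d+2)}\le10^{-7}$ for all $j\ge2J$. Then choose $c_1\in(0,\frac12]$ with
$$C_1^3c_1^2(J+1)\le\tfrac14,\qquad6C_1^3c_1^2\le\delta/(2d+2).$$
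For regular $j$, apply Lemma 6 with $t=c_1t_j$. The parameter in Lemma 4 is $\theta=C_1^3c_1^2\log(2^j/\alpha)$. There are three cases.

1. If $2^j\le\alpha^{-J}$, then $\theta\le\frac14\log(1/\alpha)$.
2. If $2^j>\alpha^{-J}$ and $N_j\ge2^{\delta j}$, then $j\ge2J$ and $e^{3\theta}\le2^{\delta j/(2d+2)}$. So $\gamma e^{3\theta}\le10^{-7}$.
3. If $2^j>\alpha^{-J}$ and $N_j<2^{\delta j}$, then $t_j^p|T_j|\le2j\,2^{-\delta j}\varepsilon^p$. These terms sum to at most $Ct_0^p$.

In cases 1 and 2, Lemma 4 gives $|T_j|\le32\,\mathbb E_f|\{\Delta\ge c_1t_j\}|$. Since $t_j$ grows geometrically, $\sum_jt_j^p1_{\{\Delta\ge c_1t_j\}}\le C\Delta^p$. So these terms sum to at most $C\,\mathbb E_f\int\Delta^p$.

Lemma 3 with the constant function $\phi=t_0/2$ gives $t_0^p\le C\,\mathbb E_f\int\Delta^p$. Together with (7), this proves (b). ∎

*Remark.* Lemmas 2 and 3 give $\mathbb E_f\Delta(x)^2\ge c\varepsilon^2/|D_x|$ for convex $f$, and $|D_x|\le C_\Omega\operatorname{dist}(x,\partial\Omega)$. For monotone $f$, Lemma 3 with $\phi=t1_{\{y\ge x\}}$ gives the lower bound $c\varepsilon^2/\prod_i(\frac12-x_i)$. Neither bound is integrable, so $\mathbb E_f\int\Delta^2=\infty$.

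## 5. Proof of Theorem 2

**Lower bounds.** Apply Lemma 2 with $t=c_0\rho_f(x,\tau)$, where $c_0\le1$. Then $\|\psi_+\|_2^2\le Ct^2|M_x(t)|\le\tau^2/4$ if $c_0=c_0(d)$ is small.

For $\tau=\varepsilon\sqrt{\log(1/\alpha)}$, Lemma 3 gives $\mathrm{Len}^*(f,x)\ge t/7$. For $\tau=\varepsilon$, the laws under $f$ and $g=f+\psi_+$ have total variation distance at most $1/4$, while $g(x)-f(x)=t$. Le Cam's two-point argument gives the lower bound in (b).

**Upper bounds.** A union bound over all window shapes would cost a logarithmic factor. We avoid it by showing that all nearly optimal windows have nearly the same shape.

Fix $z\ge1$ and put $\tau=z\varepsilon$ and $\rho=\rho_f(x,\tau)$. For $E\in\mathcal N_x$ define
$$\sigma(E)=\tau|E|^{-1/2},\qquad R(E)=b(E)+\sigma(E).$$
Let $E^*$ be the ellipsoid given by Lemma 1(a) for $M_x(\rho)$. Then $R(E^*)\le C\rho$.

**Lemma 7.** *If $\mu\ge2$ and $R(E)\le\mu\rho$, then $\mu^{-C}E^*\subset E\subset\mu^CE^*$. Consequently, at most $\mu^C$ members of $\mathcal N_x$ have $R(E)\le\mu\rho$.*

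*Proof.* By (3) and (2), $E/2\subset M_x(2^d\mu\rho)\subset C\mu E^*$. Also $|E|\ge\tau^2/(\mu\rho)^2\ge\mu^{-2}|E^*|$.

In coordinates where $E^*=\mathbb B$, the semi-axes of $E$ are at most $C\mu$ and have product at least $\mu^{-2}$. So each is at least $c\mu^{-d-1}$. The count follows from Lemma 1(b). ∎

The next lemma serves both statistical models. Suppose that for $E\in\mathcal N_x$ we have statistics
$$\bar Y_E=f(x)+b(E)+\varepsilon|E|^{-1/2}Z_E,\qquad P(|Z_E|>u)\le Ce^{-cu^\beta},\tag{8}$$
where $\beta\in\{1,2\}$. No independence is required. Let $\hat E$ minimize
$$\hat R(E)=|\bar Y_E-\bar Y_{E/2}|+\sigma(E),$$
with ties broken by the lexicographic order of the defining matrices.

**Lemma 8.** *The minimizer exists almost surely. There is a random variable $\Xi\ge0$ with $P(\Xi>u)\le Ce^{-cu^\beta}$ such that, with $\xi=1+\Xi/z$,*
$$\hat R(\hat E)\le C\xi\rho,\qquad|\bar Y_{\hat E}-f(x)|\le C\xi^4\hat R(\hat E).$$

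*Proof.* Put
$$\Lambda(E)=\log\big(e+R(E)/\rho\big),\qquad\Xi=\sup_{E\in\mathcal N_x}\frac{|Z_E|+2^{d/2}|Z_{E/2}|}{\Lambda(E)} .$$
By Lemma 7, at most $e^{Cj}$ ellipsoids have $j\le\Lambda(E)<j+1$. For $u\ge C$ this gives
$$P(\Xi>u)\le\sum_{j\ge1}Ce^{Cj}e^{-c(uj)^\beta}\le Ce^{-cu^\beta},$$
and enlarging $C$ covers smaller $u$.

By (3), $b(E)-b(E/2)$ lies in $[b(E)/2,b(E)]$. The absolute noise terms in $\bar Y_E$ and $\bar Y_{E/2}$ sum to at most $(\xi-1)\Lambda(E)\sigma(E)$. Therefore, for all $E$,
$$\frac{R(E)}{2\xi\Lambda(E)}\le\hat R(E)\le\xi\Lambda(E)R(E),\qquad|\bar Y_E-f(x)|\le\xi\Lambda(E)R(E).\tag{9}$$
By (9) and Lemma 7, the sublevel sets of $\hat R$ are finite. So $\hat E$ exists, and $\hat R(\hat E)\le\hat R(E^*)\le C\xi\rho$.

The ratio $r=R(\hat E)/\rho$ now satisfies $r\le C\xi^2\log(e+r)\le C\xi^2(1+\sqrt r)$. Hence $r\le C\xi^4$ and $\Lambda(\hat E)\le C\xi$. By (9),
$$|\bar Y_{\hat E}-f(x)|\le2\xi^2\Lambda(\hat E)^2\hat R(\hat E)\le C\xi^4\hat R(\hat E).\qquad∎$$

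In the white noise model, (8) holds with $\bar Y_E=\bar Y(x+E)$ and $\beta=2$.

For (b), take $z=1$ and $\hat f(x)=\bar Y_{\hat E}$. Its error is at most $C\xi^5\rho$, and $\mathbb E\xi^{10}\le C$.

For (a), take $z=\sqrt{\log(1/\alpha)}\ge1$. Then $\xi\le C$ with probability at least $1-\alpha$, uniformly in $f$. So
$$\hat I=\big[\bar Y_{\hat E}-C_2\hat R(\hat E),\ \bar Y_{\hat E}+C_2\hat R(\hat E)\big]$$
is honest for a suitable $C_2=C_2(d)$. Its expected length is at most $C\rho\,\mathbb E\xi\le C\rho$. ∎

## 6. Proof of Theorem 3

Constants in this section may depend on $\alpha$. For $k\in\mathbb N_0^d$ let $B_k=\prod_i[0,2^{-k_i-1})$.

### 6.1 Lower bound

*The functions.* Put $J=\lfloor\frac12\log_2n\rfloor$ and $s=\lceil2d\log_2J\rceil$. Let $\mathcal K$ consist of those $k$ with $\sum k_i=J$ and with $k_1,\dots,k_{d-1}$ divisible by $s$. Its cardinality is $N\asymp(J/s)^{d-1}$.

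The boxes $B_k$, $k\in\mathcal K$, have volume $v=2^{-J-d}$, and any two meet in volume at most $2^{-s}v$. So the set $O$ of points lying in at least two of them has $|O|\le N^22^{-s}v=o(v)$.

Let $\sigma=\varepsilon/\sqrt v$, which is at most 1 for large $n$. For $\theta\in[0,1]^{\mathcal K}$ define
$$f_\theta(y)=\sigma\min\big(\{1\}\cup\{\theta_k:y\in B_k\}\big)\quad\text{if }y\ge0,$$
and $f_\theta(y)=0$ otherwise. Then $f_\theta\in\mathcal M$, $|f_\theta|\le1$ and $f_\theta(0)=\sigma\min_k\theta_k$.

*The priors.* Let $m=\lceil2\log_2N\rceil$. By the extremal property of Chebyshev polynomials, every polynomial $P$ of degree at most $m$ satisfies
$$|P(0)|\le\Big(\frac{m+1}{m-1}\Big)^m\sup_{[m^{-2},1]}|P|\le9\sup_{[m^{-2},1]}|P| .$$
By the Hahn–Banach and Riesz theorems, there is a signed measure $\mu$ on $[m^{-2},1]$, of total variation at most 9, with $\int P\,d\mu=P(0)$ for all these $P$.

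Normalize $\mu_+$ and $\delta_0+\mu_-$ to probability measures $\nu_0$ and $\nu_1$. They have the same first $m$ moments, $\nu_0$ is supported in $[m^{-2},1]$, and $\nu_1\{0\}\ge1/9$. Let $\bar P_i$ be the law of the data when the $\theta_k$ are drawn independently from $\nu_i$.

*The mixtures are close.* Setting the signal to zero on $O$ changes each law by $o(1)$ in total variation, because $\sigma^2|O|/\varepsilon^2=o(1)$. After this change, a sufficient statistic consists of independent variables $N(a_k\theta_k,1)$, where $a_k^2=|B_k\setminus O|/v\le1$.

Expand the density of $N(\vartheta,1)$ relative to $N(0,1)$ as $\sum_j\vartheta^jH_j/j!$, in Hermite polynomials. Orthogonality and moment matching bound the $L^1$ distance between the two mixtures in one coordinate by $(\sum_{j>m}1/j!)^{1/2}\le C2^{-m}$. Summing over the $N$ coordinates shows that $\bar P_0$ and $\bar P_1$ have total variation distance $o(1)$.

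*Conclusion.* Call $\theta$ *good* if at least $N/10$ of its coordinates vanish. Under $\nu_1$ this has probability $1-o(1)$.

An honest interval contains a point of $[\sigma/m^2,\infty)$ with $\bar P_0$-probability at least $3/4$. So it does so with $\bar P_1$-probability at least $3/4-o(1)$. For good $\theta$ it contains $0$ with probability at least $3/4$. Hence some good $\theta$ has $\mathbb E_{f_\theta}|I|\ge\sigma/(3m^2)$.

For this $\theta$, let $A=\bigcup_{\theta_k=0}B_k$, so that $|A|\ge Nv/20$. The interval
$$\big[\bar Y(-A)-C\varepsilon|A|^{-1/2},\ \bar Y(A)+C\varepsilon|A|^{-1/2}\big]$$
is honest over $\mathcal M$. Since $f_\theta$ vanishes on $A\cup(-A)$, we get $\mathrm{Len}^*(f_\theta,0)\le C\sigma/\sqrt N$. Thus $\mathrm{Price}_n\ge c\sqrt N/m^2$, which is the stated bound.

### 6.2 Upper bound

Now take $J=\lceil2\log_2n\rceil$ and $z=\sqrt{2\log(2J^d/\alpha)}$. Define
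$$U=\min_{k\in\{1,\dots,J\}^d}\{\bar Y(B_k)+z\varepsilon|B_k|^{-1/2}\},$$
and define $L$ symmetrically using $-B_k$. By a union bound, $[L,U]$ is honest.

Let $|f|\le1$ and $t=8\,\mathrm{Len}^*(f,0)$, which is positive by Lemma 3. Put $A=\{y\in\Omega:y\ge0,\ f(y)<f(0)+t\}$. Lemma 3, applied to $(f(0)+t-f)_+1_{\{y\ge0\}}$, forces $t^2|A|>\varepsilon^2/4$. Since $|A|=2^{-d}$ when $t>2$, we have $|A|\ge c/n$ in all cases.

The cells $\prod_i[2^{-k_i-1},2^{-k_i})$, $k\in\{1,\dots,J\}^d$, therefore cover at least half of $A$ for large $n$. The cell with index $k$ has volume $|B_k|$, and if it meets $A$ then $B_k\subset A$.

Let $u$ be the largest volume of a cell meeting $A$. For fixed $k_1,\dots,k_{d-1}$, the cells meeting $A$ have total volume at most $2u$. So $|A|\le4uJ^{d-1}$, and
$$\mathbb E_f(U-f(0))_+\le t+(z+1)\varepsilon u^{-1/2}\le Ctz\,J^{(d-1)/2}.$$
The same argument applies to $L$. ∎

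## 7. Proof of Theorem 4

### 7.1 The estimator

For $E\in\mathcal N_x$, let $[y]_E$ denote $y$ clipped to $[-\sqrt{|E|}/\varepsilon,\sqrt{|E|}/\varepsilon]$. Put
$$\bar Y_E=\frac1{n|E|}\sum_{i=1}^n\frac{[Y_i]_E}{q(X_i)}1_{\{X_i\in x+E\}} .$$
Clipping at level $T$ changes $y$ by at most $y^2/T$. So the mean of $\bar Y_E$ is within $\varepsilon|E|^{-1/2}$ of $f(x)+b(E)$. Each of the $n$ terms of $\bar Y_E$ is bounded by $\varepsilon|E|^{-1/2}$, and their variances sum to at most $\varepsilon^2/|E|$. Bernstein's inequality gives (8) with $\beta=1$.

Take $z=1$, and let $\hat f(x)$ be $\bar Y_{\hat E}$ clipped to $[-1,1]$. Since $|f|\le1$, Lemma 8 proves (a).

### 7.2 Integrating the pointwise bound

The following lemma does not require $|\Omega|=1$.

**Lemma 9.** *Let $r\ge1$ and $0<t\le\eta$, and let $Q\subset r\mathbb B$ be measurable. Suppose that $x+h\in\Omega$ and $f(x+h)-f(x)\le r\eta$ whenever $x\in Q$ and $|h|<\eta$. Then*
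$$\int_Q\frac{dx}{|M_x(t)|}\le Cr^dt^{-d/2}.$$

*Proof.* Define the approximate subdifferential
$$\partial(x)=\{y:f(x')\ge f(x)+\langle y,x'-x\rangle-(d+2)t\ \text{ for all }x'\in\Omega\}.$$
Take $\ell$ and $\psi$ from Lemma 2, and let $K=(d+1)M_x(t)$. If $\|h\|_K>1$, concavity gives $\psi(x+h)\le t(1-\|h\|_K)$. Hence $\psi(x+h)\le(d+3)t-t\|h\|_K$ whenever $x+h\in\Omega$. This implies $\nabla\ell+tK^\circ\subset\partial(x)$, so
$$|\partial(x)|\ge ct^d/|M_x(t)| .$$

We next bound the volume of $\{(x,y):x\in Q,\ y\in\partial(x)\}$. On this set the hypotheses give $|y|\le r+d+2$, so $|x+y|\le Cr$. Any two of its points satisfy $\langle y-y',x-x'\rangle\ge-2(d+2)t$. If $x+y=x'+y'$, this reads $|x-x'|^2\le2(d+2)t$.

The map $(x,y)\mapsto(x,x+y)$ preserves volume. By Fubini's theorem, the set therefore has volume at most $Cr^dt^{d/2}$. Comparing the two bounds proves the lemma. ∎

Write $\rho(x)=\rho_f(x,\varepsilon)$. By its definition,
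$$\rho(x)^2\le t^2+\varepsilon^2/|M_x(t)|\qquad\text{for every }t>0.\tag{10}$$

**Proof of (c).** Choose $r_0>0$ with $r_0\mathbb B\subset\Omega$. Apply Lemma 9 with $Q=(1-\delta)\Omega$ and $t=\eta=r_0\delta$. By (10), $\int_Q\rho^2=O(\delta^2+n^{-1}\delta^{-d/2})=O(\delta^2)$. Also $|f((1-\delta)x)-f(x)|=O(\delta)$. Now use (a).

**Proof of (b).** For $y\in\Omega$ let $Q_y=y+\frac12D_y$. The integral in Lemma 9 is invariant under affine changes of variables. Normalize $D_y$ by John's theorem, and apply the lemma with $\eta=\frac12$ and $r=4\sqrt d$. This gives $\int_{Q_y}|M_x(t)|^{-1}dx\le Ct^{-d/2}$ for $t\le\frac12$.

If $\varepsilon^2\le|D_y|$, take $t=\frac12(\varepsilon^2/|D_y|)^{2/(d+4)}$ in (10). We obtain
$$\frac1{|Q_y|}\int_{Q_y}\min(1,\rho^2)\le C\big(\varepsilon^2/|D_y|\big)^{4/(d+4)},$$
and this is trivial if $\varepsilon^2>|D_y|$.

If $y\in x+\frac13D_x$, then $D_y\supset\frac23D_x$, so $x\in Q_y$. This in turn gives $D_x\supset\frac12D_y$, so $|Q_y|\le|D_x|$. Hence $\int1_{\{x\in Q_y\}}|Q_y|^{-1}dy\ge3^{-d}$ for every $x$. Integrating the previous display over $y$ yields
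$$\int_\Omega\min(1,\rho^2)\le C\int_\Omega\big(\varepsilon^2/|D_y|\big)^{4/(d+4)}dy.\tag{11}$$

Let $P_1,\dots,P_k$ be the open simplices. For $x\in P_i$ put $u(x)=|(P_i-x)\cap(x-P_i)|\le|D_x|$. Let $\beta_0,\dots,\beta_d$ be the barycentric coordinates of $x$, with $\beta_0$ the largest. Changing each $\beta_j$, $j\ge1$, by less than $\beta_j/d$ keeps the point in $P_i$. So $u(x)\ge c|P_i|\beta_1\cdots\beta_d$. For $0\le s<1$ it follows that
$$\int_\Omega u^{-s}\le C(1-s)^{-d}\sum_i|P_i|^{1-s}\le C(1-s)^{-d}k^s.\tag{12}$$
Combining (a), (11) and (12), with $s=4/(d+4)$, proves the first claim.

If $f$ is affine on each $P_i$, then $|M_x(t)|\ge u(x)$ for all $t$. So $\min(1,\rho^2)\le(\varepsilon^2/u)^s$. Apply (12) with $s=1-1/\log(en)$, and use $k\varepsilon^2\ge1/n$. This proves the second claim.

### 7.3 Computation

We show that a window far from optimal can always be improved by a nearby window.

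**Lemma 10.** *There is $C_3=C_3(d)$ such that the following holds. If $\nu\ge2$, $E\in\mathcal N_x$ and $R(E)>C_3\nu\rho$, then some $E'\in\mathcal N_x$ satisfies $R(E')\le R(E)/\nu$ and $\nu^{-C}E\subset E'\subset\nu^CE$.*

*Proof.* Let $t=R(E)/(2\nu)$ and $F=E/(2^{d+2}\nu)$. By (3) and convexity, $F\subset M_x(t)$. Put $G=M_x(t)\cap\mu F$, where $\mu=C_4\nu^{d+2}$. We claim that $|G|\ge(9\sqrt d)^d\tau^2/t^2$ if $C_3$ and $C_4$ are large.

If $M_x(t)\subset\mu F$, then $|G|\ge|M_x(\rho)|=\tau^2/\rho^2$, and the claim follows from $t>C_3\rho/2$. Otherwise $G$ contains a point of $F$-gauge at least $\mu/2$. By (1),
$$|G|\ge c\mu|F|\ge c\mu\nu^{-d}\tau^2/R(E)^2\ge cC_4\tau^2/t^2,$$
which again proves the claim.

Let $E'$ be the ellipsoid given by Lemma 1(a) for $G$. Then $b(E')\le t$, $\sigma(E')\le t$, and $F/(9\sqrt d)\subset E'\subset\mu F$. ∎

**Proof of (d).** Start from the ball $E_0\in\mathcal N_x$ whose radius is a power of 2 in $(\frac1{2n},\frac1n]$. From the current ellipsoid $E$, move to the minimizer of $\hat R$ among all $E'\in\mathcal N_x$ with $E/\mu_n\subset E'\subset\mu_nE$. Here $\mu_n=(\log n)^C$, and ties are broken as before. Stop after $C\log n$ steps.

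By the proof of Lemma 1(b), each step lists $(\log n)^C$ candidates. Each candidate costs one containment test and $Cn$ operations. It remains to show that the algorithm ends at $\hat E$.

With probability at least $1-1/n$ we have $\xi\le C\log n$. Work on this event. Since $\rho\ge\varepsilon\ge n^{-1/2}$,
$$R(E_0)\le2+C\varepsilon n^{d/2}\le n^C\varepsilon\le n^C\rho .$$
By (9), every $E$ with $\hat R(E)\le\hat R(E_0)$ has $R(E)\le n^{C}\rho$. This covers $\hat E$ and all visited ellipsoids. For all $E$ with $R(E)\le n^C\rho$, (9) also gives
$$B^{-1}\le\hat R(E)/R(E)\le B,\qquad B=C\log^2n .$$

Take $\nu=2B^2$. While $R(E)>C_3\nu\rho$, Lemma 10 provides a candidate with $\hat R(E')\le\hat R(E)/2$. Since $\varepsilon\le\hat R\le n^C\varepsilon$ along the path, this can happen at most $C\log n$ times.

Once $R(E)\le C_3\nu\rho$, we have $R(\hat E)\le B^2R(E)\le C\nu^2\rho$. By Lemma 7, both $E$ and $\hat E$ lie between $\nu^{-C}E^*$ and $\nu^CE^*$. So $\hat E$ is a candidate if the exponent in $\mu_n$ is large enough. The algorithm moves to $\hat E$ and stays there. ∎
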